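\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\begin{document}

\title{ON THE DIMENSION OF THE BULK IN THE COSMOLOGICAL CONSTANT PROBLEM}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It has been proposed that the vacuum energy is separated from the cosmological constant when space-time is embedded in a flat bulk and gravity is generated by Nash's deformations. For this to work, the deformations must produce every local perturbation of the metric. The known sufficient condition, freeness of the embedding, needs fourteen dimensions.

We show that the exact threshold is eleven. More generally, for a generic map of an $n$-manifold into $D$ flat dimensions, the metric perturbation equation is solved by a differential operator if and only if $D>n(n+1)/2$. This proves a conjecture of Gromov. We then show that every smooth space-time has, around each point, an embedding of this kind in eleven-dimensional Minkowski space. On these embeddings the Regge--Teitelboim equations are exactly Einstein's, with no initial or boundary constraints, so the extrinsic curvature absorbs none of the vacuum energy. If the deformations preserve the four-volume, the vacuum energy drops out exactly and the cosmological constant is an integration constant. Its value is not predicted.
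\end{abstract}

\section{Vacuum Energy and the Embedding Space}

Since the work of Zel'dovich \cite{Zel}, the quantum vacuum has been treated as a gravitational source $-\rho_v g_{\mu\nu}$. In signature $(-+++)$, Einstein's equations then read
\be
\mathcal E_{\mu\nu}\equiv G_{\mu\nu}+(\Lambda+8\pi G\rho_v)g_{\mu\nu}-8\pi G\,T_{\mu\nu}=0 .\label{E}
\ee
The observed value of $\Lambda+8\pi G\rho_v$ lies some 120 orders of magnitude below the usual estimate of its second term \cite{Wein}.

Maia, Capistrano and Monte \cite{MCM} argued that this link is broken if space-time is a submanifold of a bulk, with its metric generated by Nash's deformations \cite{Nash}. They worked in five flat dimensions, where their equations contain a term $Q_{\mu\nu}$ quadratic in the extrinsic curvature. There are two difficulties. By the Gauss equation, that term equals the Einstein tensor up to sign, so it is not an independent source. Also, no curved vacuum space-time embeds in five flat dimensions \cite{KS}. It therefore remains to find a bulk which carries the whole gravitational field, and to see what becomes of $\rho_v$ in it.

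A dynamics for the embedding is obtained by varying the Einstein--Hilbert action with respect to it, as Regge and Teitelboim did \cite{RT}. In their bulk of dimension $D=10$ there are extra, non-Einstein solutions \cite{DPR}. These can be removed by imposing Einstein's constraints initially or through boundary conditions \cite{PF,BDB}. Without such conditions, equivalence with general relativity is known for free embeddings, whose first and second derivatives are linearly independent. These need $D\ge14$ \cite{BDB,Will}.

The same gap exists in geometry. Put $s=n(n+1)/2$. Gromov conjectured that for $D>s$ the induced metric is an open function of the map, on an open dense set of maps of an $n$-manifold \cite{Gro17}. The best general result known to us is De Leo's \cite{DeL17}, for maps of full 2-rank with $D\ge n+s-\sqrt{n/2}+1/2$. For $n=4$ this is again $D\ge14$. Openness on smaller sets was obtained for $n=2$, $D=4$ \cite{DL}, and for $\R^n$ with $D=n+s-1$ \cite{DeL10}. Long has recently embedded every smooth Riemannian 4-metric locally in $\R^{10}$ \cite{Long}. His inverse of the linearized equation is not local, and it does not exclude extra solutions.

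In section 2 we prove Gromov's conjecture. Generic maps need not include any solution of Einstein's equations, so in section 3 we show that every space-time is locally induced by one of the good maps in $D=11$. Section 4 returns to the vacuum energy.

\section{Regular Embedded Structures}

Let $V_n$ be a manifold, $n\ge2$, and let $X:V_n\to\R^D$ be a smooth map into a flat bulk of any signature. (Indices: $\mu,\nu=1,\dots,n$ and $a,b=1,\dots,q$, where $q=s-n+1$. We write $m_k=\binom{k+n}{n}$.) A deformation $\delta X$ changes the induced metric $g_{\mu\nu}=\p_\mu X\cdot\p_\nu X$ by
\[
\delta g_{\mu\nu}=\ell_X(\delta X)=2\,\p_{(\mu}X\cdot\p_{\nu)}\delta X .
\]
For normal deformations this is Nash's formula $\delta g_{\mu\nu}=-2k_{\mu\nu a}\delta y^a$. If $\tau^{\mu\nu}$ is a symmetric tensor density and $\delta X$ has compact support, then
\be
\int\tau^{\mu\nu}\delta g_{\mu\nu}=-2\int P_X\tau\cdot\delta X,\qquad P_X\tau=\p_\mu(\tau^{\mu\nu}\p_\nu X).\label{P}
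\ee
We call a solution of $P_X\tau=0$ a \emph{stress}.

By taking adjoints, $\ell_X$ has a differential right inverse exactly when $P_X$ has a differential left inverse. In that case there is no nonzero stress on any open set, and every $\delta g$ comes from a deformation with no larger support. The passage to the adjoint, and the plan of combining a dimension count with the exclusion of characteristic submanifolds, are Gromov's \cite[2.3.8]{Gro86}. We also use his implicit function theorem \cite[2.3.2]{Gro86}, which is restated in \cite{DeL17}:

\begin{quote}
Let a set of maps be defined by an open condition on jets of fixed order. Suppose that on this set $\ell_X$ has a differential right inverse of fixed order, whose coefficients are smooth functions of a finite jet of $X$. Then $X\mapsto g$ is an open map on this set, in the Whitney $C^\infty$ topology.
\end{quote}

Take first $D=s+1$ and write $X$ as a graph $(x,Y(x))$, with $Y$ in $\R^q$. The stress equation becomes
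\be
\p_\mu\tau^{\mu\nu}=0,\qquad K^a_{\mu\nu}\tau^{\mu\nu}=0,\qquad K^a_{\mu\nu}=\p_\mu\p_\nu Y^a .\label{sys}
\ee
Its symbol is the $(s+1)\times s$ matrix $S(\xi):\tau\mapsto(\tau\xi,K\tau)$. We denote by $M(\xi)$ any of its maximal minors.

Let $A$ be the ring of complex polynomials in the derivatives of $Y$ of order at least 2. Let $A_k$ be the subring involving orders up to $k$, and $J_k$ the corresponding complex space of jets. Let $N$ be the $A$-module generated by the symbols $\p^\alpha\tau^{\mu\nu}$, modulo all derivatives of the equations (\ref{sys}). The total derivatives $\p_\mu$ act on $A$ and on $N$. Define the ideal
\[
I=\{f\in A:\ f\tau^{\mu\nu}=0\ \text{in $N$ for all }\mu,\nu\}.
\]
Thus $f\in I$ means that $f\tau$ is obtained by applying a differential operator, with coefficients in $A$, to the left sides of (\ref{sys}). Dividing by $f$ gives a left inverse of $P_X$ wherever $f\neq0$. Since (\ref{sys}) is real, $I$ contains the real and imaginary parts of its elements.

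Now let $D>s$, and fix an integer $k_0$, depending only on $n$ and large enough for the proofs below. We call $X$ \emph{regular} if each point has the following property. In some affine coordinates of the bulk, the first $n$ components of $X$ form a chart there, and the next $q$ components $Y$ satisfy $f(Y)\ne0$ there for some $f\in I\cap A_{k_0}$.

\begin{theorem}\label{T1}
If $D>s$, the regular maps are open and dense in $C^\infty(V_n,\R^D)$, in the Whitney topology. On them $\ell_X$ has a differential right inverse, and $X\mapsto g$ is open. If $D\le s$, no map has such an inverse on any nonempty open set.
\end{theorem}

The last assertion is elementary, and we claim no novelty for it. The others rest on four lemmas. We use repeatedly that a nonzero scalar operator with constant coefficients is onto on polynomials.

\begin{lemma}\label{L1}
$I\neq0$.
\end{lemma}
\begin{proof}
The divergence-free polynomial tensors $\tau$ of degree at most $k$ form a space of dimension $sm_k-nm_{k-1}$. Fix one with $\tau(0)\ne0$. The condition $K\tau=O(x^{k+1})$ is then $qm_k$ independent linear equations on $Y\in J_{k+2}$, because it is triangular in the degree, with diagonal $\tau^{\mu\nu}(0)\p_\mu\p_\nu$. So the jets which admit some such $\tau$ have codimension at least
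\[
qm_k-sm_k+nm_{k-1}=nm_{k-1}-(n-1)m_k .
\]
This is positive for $k>n(n-1)$. At a generic jet, finitely many derivatives of (\ref{sys}) therefore force $\tau(0)=0$. Hence each $\tau^{\mu\nu}$ is a combination of these equations over the fraction field of $A$. Clearing denominators gives a nonzero element of $I$.
\end{proof}

\begin{lemma}\label{L2}
If $hf^r\in I$, with $h,f\in A$ and $r\geq1$, then a power of $hM(\p f)$ lies in $I$.
\end{lemma}
\begin{proof}
Apply $\p_\mu$ to $h^2f^r\tau^{\mu\nu}=0$, and use $hf^r\tau=0$ and $\p_\mu\tau^{\mu\nu}=0$. This gives $(\p_\mu f)\sigma^{\mu\nu}=0$ for $\sigma=h^2f^{r-1}\tau$. Also $K\sigma=0$, so $S(\p f)\sigma=0$. By Cramer's rule $h^2M(\p f)f^{r-1}\in I$. Repeat this $r$ times.
\end{proof}

\begin{lemma}\label{L3}
The set $B$ of complex $K$ for which $S(\xi)$ has a kernel for every $\xi$ has codimension greater than $n$.
\end{lemma}
\begin{proof}
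Let $E=\ker K$. The stratum $\dim E=n-1+e$ has codimension $e(n-1+e)$, which settles $e\ge2$. The stratum $e=1$ is irreducible of codimension $n$. It is not contained in $B$: take for $E$ the diagonal matrices and $\xi=(1,\dots,1)$.

For $e=0$ the codimension can be computed in the space of bases $\tau_1,\dots,\tau_{n-1}$ of $E$, since both spaces are bundles over the Grassmannian. On $B$ the vectors $\tau_i\xi$ are dependent for each coordinate covector $\xi$. So the following $n+1$ polynomials vanish:
\[
\det(\tau_i^{\mu c})_{1\le\mu\le n-1}\quad(c=1,\dots,n),\qquad \det(\tau_i^{\mu n})_{2\le\mu\le n}.
\]
Use a lexicographic order which ranks the variables first by increasing $i$ and then by increasing sum of the upper indices. The leading monomials are $\prod_i\tau_i^{ic}$ and $\prod_i\tau_i^{i+1,n}$. They are pairwise coprime, so the codimension is at least $n+1$.
\end{proof}

\begin{lemma}\label{L4}
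For large $k$, the zero set $Z_k\subset J_k$ of $I\cap A_k$ has codimension greater than $n$.
\end{lemma}
\begin{proof}
By Lemma \ref{L1}, $Z_k\ne J_k$ for large $k$. Clearly $Z_{k+1}$ lies in the preimage of $Z_k$. Let $W$ be a component of $Z_k$ of codimension at most $n$. We show that its preimage $\widetilde W\subset J_{k+1}$ is not contained in $Z_{k+1}$. The codimension then increases at each step until it exceeds $n$.

Let $j\ge2$ be the least order such that the ideal of $W$ is generated in $A_j$. Some $f\in A_j$ in this ideal has a partial derivative, in a variable of order $j$, which does not vanish identically on $W$. Otherwise these partial derivatives would preserve the ideal, and it would be generated in lower order.

Choose $h\in A_k$ which vanishes on the other components of $Z_k$ but not on $W$. Then $(hf)^r\in I$ for some $r$. By Lemma \ref{L2}, every $hM(\p f)$ vanishes on $Z_{k+1}$.

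By Lemma \ref{L3}, there is a point of $W$ where $K\notin B$ and the above partial derivative is nonzero. On $\widetilde W$ the variables of order $j+1$ are free. They enter $\p_\mu f$ through the linear expression
\[
\sum_{a,\,|\alpha|=j}\frac{\p f}{\p Y^a_\alpha}\,Y^a_{\alpha+\mu}.
\]
This takes every value, because its transpose multiplies linear forms by a nonzero vector of polynomials and so is injective. We may therefore choose $\p f$ so that some $M(\p f)\ne0$. As $\widetilde W$ is irreducible, $hM(\p f)$ does not vanish identically on it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $D>s$. Regularity is an open condition on $k_0$-jets. The jets whose first $s+1$ components are not immersive have codimension $s-n+2>n$. At any other jet, some $n$ of these components form a chart, and passing to the jet of $Y$ is a submersion. By Lemma \ref{L4}, the irregular jets thus lie in a countable union of submanifolds of codimension greater than $n$. Thom's transversality theorem gives density.

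The ideal $I\cap A_{k_0}$ is finitely generated, so the local left inverses of $P_X$ have bounded order. A partition of unity on the set of regular jets combines them into one left inverse. Its adjoint gives the right inverse of $\ell_X$, and Gromov's theorem gives openness.

Conversely, suppose that $\ell_X\mathcal R=1$ on an open set, and put $\Pi=1-\mathcal R\ell_X$. Then $\ell_X\Pi=0$, $\Pi\mathcal R=0$ and $\Pi^2=\Pi$. Let $e=(1,0,\dots,0)$, and let $L\phi=(\Pi(\phi e))^1$. Since $\ell_Xe=0$, we have $L1=1$. So $L$ has a nonzero principal symbol at some point, and there it is onto on formal power series.

The operator $V\mapsto(\ell_XV,(\Pi V)^1)$ sends $\mathcal Rh+\Pi(\phi e)$ to $(h,L\phi)$. If its order is $r$, it maps $(k+r)$-jets of $D$ functions onto $k$-jets of $s+1$ functions. Hence $Dm_{k+r}\ge(s+1)m_k$ for all $k$, which gives $D>s$.
\end{proof}

\section{Space-times in Eleven Dimensions}

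From now on $n=4$, $s=10$ and $q=7$.

\begin{theorem}\label{T2}
Every smooth Lorentzian metric in four dimensions is induced, near each point, by a regular embedding in the Minkowski space $\R^{1,10}$.
\end{theorem}

The work is to find one regular embedding which is flat to infinite order at a point. Openness and rescaling then give all other metrics. Flat reference data and rescaling are also used in \cite{Long}, which credits data built from rank-one forms to Yang and Wang. The study of the characteristic variety of isometric embeddings goes back to \cite{BGY}.

\paragraph{Step 1: the second derivatives.}
At the origin take $K=K_0$, where $K_0^a=l^a\otimes l^a$ for seven real covectors $l^a$. Write $S_0$ for the symbol there. The kernel $E$ of $K_0$ is the space of quadrics through seven points of $\mathbb P^3$. We choose the points so that $\dim E=3$ and $\det\tau=0$ is a smooth quartic curve in $\mathbb P(E)$.

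This is possible for the following reasons. A general net of quadrics has a smooth quartic, by Bertini's theorem, because the singular locus of $\det\tau=0$ has codimension 3 in $\mathbb P^9$. The map from seven points to their net is a map between varieties of dimension 21. Its fibre over the net through the vertices of a cube is finite and nonempty, so it is dominant. Finally, real points are Zariski dense.

Let $C\subset\mathbb P^3$ be the set of complex $\xi$ where $S_0(\xi)$ has a kernel. For $\xi\in C$ this kernel is spanned by a single $\tau_0\in E$, since the quartic contains no line. Smoothness of the quartic at $\tau_0$ means that $\tau_0$ has rank 3 and that $\sigma(\xi,\xi)\ne0$ for some $\sigma\in E$. Thus $C$ is a curve in bijection with the quartic. It contains no line, since a line admits no nonconstant map to a curve of genus 3.

The cokernel of $S_0(\xi)$ has a basis $(e_i,c_i)$, $i=1,2$, which satisfies
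\[
e_i\cdot\tau\xi+c_i\cdot K_0\tau=0\quad\text{for all }\tau .
\]
The $c_i$ are independent, because $c=0$ forces $e=0$. The vectors $b_i=\tau_0e_i$ are also independent. Indeed $\tau_0e=0$ makes $e$ proportional to $\xi$. Taking $\tau=\sigma$ then gives $e=0$, and $c=0$ follows because $K_0$ is onto.

The signed maximal minors of $S_0(\zeta)$ are four cubics $u_\nu(\zeta)$ and seven quartics $\Delta_a(\zeta)$. They are real and satisfy
\be
\zeta_{(\mu}u_{\nu)}+\Delta_aK^a_{0\,\mu\nu}=0 .\label{syz}
\ee
For $\zeta\notin C$, both $u$ and $\Delta$ are nonzero, and the vectors annihilated by $u(\zeta)$ are exactly those of $E\zeta$.

\paragraph{Step 2: flat power series.}
The graph $(x,Y)$ in $\R^{1,3}\times\R^7$ has the flat metric $\varphi^*\eta$, with $\varphi=x+v$, if
\be
2\p_{(\mu}v_{\nu)}+\p_\mu v\cdot\p_\nu v=\p_\mu Y\cdot\p_\nu Y .\label{flat}
\ee
We solve this in formal series, writing $Y^{(j)}$ for the part of degree $j$. The equation in degree 2 is satisfied by
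\[
Y^{(2)a}=\tfrac12(l^ax)^2,\qquad v^{(3)}=\tfrac16\sum_a(l^ax)^3\,l^a .
\]
For $j\ge3$, put $y=Y^{(j)}$ and $w_\nu=v^{(j+1)}_\nu-y\cdot\p_\nu Y^{(2)}$. The equation in degree $j$ becomes
\be
\p_{(\mu}w_{\nu)}+K^a_{0\,\mu\nu}y_a=\text{a polynomial in the earlier terms}.\label{rec}
\ee
The operator on the left is $S_0(\p)^T$. It is onto, by Cramer's rule applied to a nonzero minor. Its kernel $\Gamma_j$ in this degree has
\[
\dim\Gamma_j=4\tbinom{j+4}{3}-3\tbinom{j+3}{3}\ge\tbinom{j+3}{3}.
\]
An element of $\Gamma_j$ is determined by its $y$, since Killing fields have degree at most 1. By (\ref{syz}), $\Gamma_j$ contains elements with $y=\Delta(\zeta)(\zeta x)^j/j!$.

Fix linear right inverses in (\ref{rec}). We obtain a \emph{flat series} for every sequence $\gamma_j\in\Gamma_j$, $j\ge3$. Its term $Y^{(j)}$ is the $y$ of $\gamma_j$ plus a polynomial in the earlier parameters.

\paragraph{Step 3: finite generation.}
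We claim that there are real $\gamma_3,\gamma_4$, an integer $m$, and an $h\in A_4$ not vanishing at the resulting 4-jet, such that $N[1/h]$ is generated by the derivatives of $\tau$ of order at most $m$.

Filter $N$ by the submodules $F_r$ generated by the derivatives of order at most $r$. The graded module $\mathrm{gr}\,N$ is a module over $A[\xi]$, and by Cramer's rule the minors $M$ annihilate it. Its annihilator is closed under the bracket
\[
\{a,b\}=\frac{\p a}{\p\xi_\mu}\,\p_\mu b-\p_\mu a\,\frac{\p b}{\p\xi_\mu}.
\]
This is the elementary part of the integrability of characteristics \cite{Gab}. Indeed, if $a,b$ annihilate $\mathrm{gr}\,N$ and have degrees $i,j$, the corresponding operators raise the filtration by at most $i-1$ and $j-1$. Their commutator raises it by at most $i+j-2$, and has symbol $\{a,b\}$ of degree $i+j-1$.

It suffices to find $\gamma_3,\gamma_4$ for which the polynomials
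\be
M,\qquad\{M,M'\},\qquad\{M'',\{M,M'\}\}\label{gens}
\ee
have no common zero $\xi\ne0$. By the Nullstellensatz, their multiples then span all forms of some degree $m+1$ at that 4-jet. A nonzero minor $h$ of this spanning system satisfies $hF_{r+1}\subset F_r$ for all $r\ge m$, which gives the claim.

Common zeros can occur only on $C$, so fix $\xi\in C$. Near $(K_0,\xi)$, take the Schur complement of an invertible $9\times9$ block of $S$, in bases adapted to the kernel and cokernel. It consists of two rational functions $p_1,p_2$. They lie in the local ideal of the minors, and their differentials at that point are
\[
dp_i=b_i\cdot d\xi+c_i\cdot(dK)\tau_0 .
\]
By the Leibniz rule, if all of (\ref{gens}) vanish at $\xi$, then so do $H_1=\{p_1,p_2\}$ and $H_2=\{p_1,H_1\}$.

The function $H_1$ is affine in $\gamma_3$, and $H_2$ is affine in $\gamma_4$ for fixed $\gamma_3$. Write $b_i(\zeta)=b_i\cdot\zeta$. Adding $\Delta(\zeta)(\zeta x)^3/3!$ to $Y$ changes $H_1$ by
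\[
\Phi(\zeta)=\tau_0(\zeta,\zeta)\,\big[b_1(\zeta)\,c_2\cdot\Delta(\zeta)-b_2(\zeta)\,c_1\cdot\Delta(\zeta)\big].
\]
Adding $\Delta(\zeta)(\zeta x)^4/4!$ changes $H_2$ by $b_1(\zeta)\Phi(\zeta)$.

We show that $\Phi\not\equiv0$. Write $c_i=K_0\lambda_i$ with $\lambda_i$ symmetric. By (\ref{syz}), $c_i\cdot\Delta=-u\cdot\lambda_i\zeta$. If $\Phi\equiv0$, then off $C$
\[
b_1(\zeta)\lambda_2\zeta-b_2(\zeta)\lambda_1\zeta=\sum_{j=1}^3a_j(\zeta)\,\tau_j\zeta ,
\]
where the $\tau_j$ are a basis of $E$. The $a_j$ are regular outside a set of codimension 2 and homogeneous of degree 1, so they are linear forms. They vanish on the line $b_1=b_2=0$, because this line is not contained in $C$. Hence they are combinations of $b_1$ and $b_2$.

After changing the $\lambda_i$ by elements of $E$, we therefore have $b_1(\zeta)\lambda_2\zeta=b_2(\zeta)\lambda_1\zeta$. This gives $\lambda_i\zeta=b_i(\zeta)t$ for a constant vector $t$. Symmetry of the $\lambda_i$ makes $t$ proportional to both $b_1$ and $b_2$, so $t=0$. Then $c_i=0$, a contradiction.

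Thus, for each $\xi\in C$, the equations $H_1=H_2=0$ have codimension 2 in the complexification of $\Gamma_3\times\Gamma_4$. As $C$ is a curve, the parameters for which (\ref{gens}) have a common zero lie in a proper subvariety. We fix real $\gamma_3,\gamma_4$ outside it. This proves the claim.

\paragraph{Step 4: a flat series without stress.}
We need a bound on polynomial solutions.

\begin{lemma}\label{L5}
Let $L\ne0$ be a scalar operator of order at most $r$ in four variables, with polynomial coefficients. Its polynomial solutions of degree at most $k$ form a space of dimension at most $r(k+1)^3$.
\end{lemma}
\begin{proof}
Write $Lx^\alpha=\sum_\beta c_\beta(\alpha)x^{\alpha+\beta}$, where the $c_\beta$ are polynomials of degree at most $r$. Let $\beta$ be lexicographically largest with $c_\beta\ne0$. The leading exponent of any solution is a zero of $c_\beta$. There are at most $r(k+1)^3$ such zeros in $\{0,\dots,k\}^4$.
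\end{proof}

Suppose that every flat series with the chosen $\gamma_3,\gamma_4$ has a nonzero formal solution of (\ref{sys}). By Step 3, such a solution vanishes at the origin to some order $d\le m$. For large $k$, let $T_d$ be the semialgebraic set of $(\gamma_5,\dots,\gamma_k,\tau)$, where $\tau$ is a divergence-free polynomial of degree at most $k-2$ and order $d$, with $K\tau=O(x^{k-1})$. The sets $T_0,\dots,T_m$ together project onto $\Gamma_5\times\dots\times\Gamma_k$, whose dimension grows at least like $k^4/24$. We obtain a contradiction by showing that their tangent spaces have dimension $O(k^3)$, with a constant depending only on $m$.

At a smooth point of $T_d$, put $T=\tau^{(d)\mu\nu}\p_\mu\p_\nu$. Give weight $j$ to $\delta\gamma_j$ and to $\delta\tau^{(j+d-2)}$. The weights $j>k-d$ contribute $O(k^3)$ dimensions. If a tangent vector has lowest weight $j\le k-d$, its part $(w,y,\sigma)$ of that weight satisfies
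\be
S_0(\p)^T(w,y)=0,\qquad\p_\mu\sigma^{\mu\nu}=0,\qquad K_0^a\sigma+Ty^a=0 .\label{gr}
\ee
So it is enough to bound the polynomial solutions of (\ref{gr}) of degree at most $k+1$.

Write $\Delta_a$ for $\Delta_a(\p)$, and fix $b$ with $\Delta_b\ne0$. The first equation and Cramer's rule give $\Delta_by^a=\Delta_ay^b$. The other two equations and (\ref{syz}) give $\sum_a\Delta_aTy^a=0$.

Each commutator with $\Delta_b$ lowers the degree of the coefficients of $T$. Hence $\Delta_b^{d+1}T=T'\Delta_b$ for an operator $T'$ with principal symbol $\Delta_b(\zeta)^d\,\tau^{(d)}(\zeta,\zeta)$. It follows that
\[
0=\Delta_b^{d+1}\sum_a\Delta_aTy^a=\Big(\sum_a\Delta_aT'\Delta_a\Big)y^b .
\]
The last operator is nonzero, since its principal symbol is $\Delta_b^d\,\tau^{(d)}(\zeta,\zeta)\sum_a\Delta_a^2$ and the $\Delta_a$ are real.

We now apply Lemma \ref{L5} three times. First, $y^b$ lies in a space of dimension $O(k^3)$. Second, if $y^b=0$ then $\Delta_by^a=0$ for all $a$. Third, if $y=0$ then $w=0$ and $S_0(\p)\sigma=0$, so $\Delta_b\sigma=0$. The total is $O(k^3)$, as required.

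Thus some flat series $z$ has no nonzero formal stress. Let $\mathfrak m\subset A$ be the maximal ideal of $z$. The linear functionals on $N/\mathfrak mN$ are precisely the formal solutions of (\ref{sys}) at $z$, so $N=\mathfrak mN$. By Step 3 the localization $N_{\mathfrak m}$ is finitely generated, and Nakayama's lemma gives $N_{\mathfrak m}=0$. Hence some $f\in I$ has $f(z)\ne0$. We take $k_0$ at least as large as its order.

\paragraph{Step 5: arbitrary metrics.}
By Borel's lemma, there are smooth $Y$ and $\varphi$ with these Taylor series. The map $X_0=(x,Y)\circ\varphi^{-1}$ is regular on a small ball. It induces a metric $g_0$ which agrees with $\eta$ to infinite order at the origin. By Theorem \ref{T1}, there is an $r$ such that $g_0+h$ is induced by a regular map whenever $h$ is $C^r$-small and supported in a fixed smaller ball.

Let $g$ be the given metric, in coordinates with $g(0)=\eta$. Let $\chi$ be a cutoff equal to 1 near the origin, and put
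\[
h(x)=\chi(x/\delta)\,\big(g(\epsilon x)-g_0(x)\big).
\]
Since $\eta-g_0$ vanishes to infinite order, $\chi(x/\delta)(\eta-g_0)$ is $C^r$-small for small $\delta$. With $\delta$ fixed, $h$ is then $C^r$-small for small $\epsilon$. We obtain a regular $X$ which induces $g(\epsilon x)$ near the origin. The map $\epsilon X(x/\epsilon)$ is regular, induces $g$, and is an embedding near the origin. This proves Theorem \ref{T2}.\qed

\section{The Vacuum Energy on a Regular Embedding}

We can now take up the question of section 1. Let matter and its vacuum be confined to $V_4$, and let $g$ be the induced metric. The action is
\[
\mathcal S[X]=\int\Big(\frac{R-2\Lambda}{16\pi G}-\rho_v+\mathcal L_m\Big)\sqrt{-g}\,d^4x .
\]
All deformations below have compact support, and the matter fields are held fixed.

\begin{theorem}\label{T3}
Let $X$ be a regular Lorentzian embedding of $V_4$ in $\R^{1,D-1}$, with $D\ge11$.
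\begin{enumerate}
\item[(a)] The action is stationary under all deformations if and only if (\ref{E}) holds.
\item[(b)] It is stationary under the deformations which preserve the four-volume to first order if and only if
\be
G_{\mu\nu}+\lambda g_{\mu\nu}=8\pi G\,T_{\mu\nu}\label{final}
\ee
for some constant $\lambda$. This condition involves neither $\Lambda$ nor $\rho_v$.
\item[(c)] Every smooth solution of (\ref{final}) is locally induced by a regular embedding in $\R^{1,10}$ which is stationary in the sense of (b), for all values of $\Lambda$ and $\rho_v$. Every sufficiently near embedding which is stationary in that sense also satisfies (\ref{final}) for some $\lambda$.
\end{enumerate}
\end{theorem}
\begin{proof}
We have
\[
\delta\mathcal S=-\frac1{16\pi G}\int\sqrt{-g}\,\mathcal E^{\mu\nu}\delta g_{\mu\nu},\qquad
\delta\mathrm{Vol}=\frac12\int\sqrt{-g}\,g^{\mu\nu}\delta g_{\mu\nu}.
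\]
By (\ref{P}), stationarity in (a) says that $\sqrt{-g}\,\mathcal E^{\mu\nu}$ is a stress. These are the Regge--Teitelboim equations. A regular embedding has no nonzero stress, so $\mathcal E=0$. The converse is clear.

In (b), the linear functional $\delta\mathcal S$ vanishes on the kernel of $\delta\mathrm{Vol}$ exactly when it is a constant multiple of $\delta\mathrm{Vol}$. This says that $\sqrt{-g}\,(\mathcal E^{\mu\nu}-cg^{\mu\nu})$ is a stress for some constant $c$. By regularity, that is equivalent to $\mathcal E=cg$, which is (\ref{final}) with $\lambda=\Lambda+8\pi G\rho_v-c$.

Part (c) follows from Theorem \ref{T2}, part (b), and the openness of regularity.
\end{proof}

The dimension cannot be lowered in this argument, since by Theorem \ref{T1} no differential inverse exists for $D\le10$. In $D=10$ the failure is concrete. If $X$ is analytic and $S(\xi)$ is invertible for one real $\xi$, then (\ref{sys}) is a Cauchy--Kovalevskaya system for the four components of $\tau$ along $\ker K$. It has stresses depending on four functions of three variables. These are the known extra solutions.

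Three limits of the result should be kept in view. The existence statement is local. Irregular embeddings, such as those lying in a hyperplane of $\R^{1,10}$, can still carry extra solutions, although they form a nowhere dense set. And the removal of $\rho_v$ by a volume condition is the mechanism of unimodular gravity \cite{Wein,HT}, which leaves the smallness of $\lambda$ unexplained.

In summary, the separation of the vacuum energy from the cosmological constant proposed in \cite{MCM} does not follow from the embedding alone. On a regular embedding with unrestricted deformations, $\Lambda$ and $\rho_v$ act only through their sum. The separation is exact for volume-preserving deformations, and no extrinsic term is then left in the field equations. Locally, this holds for every smooth solution of Einstein's equations in a flat bulk of eleven dimensions, the least dimension in which Nash's perturbation equation has a differential inverse.

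\end{document}
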